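\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
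\newcommand{\bT}{\mathbf{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title{N\'eron models of Shimura varieties at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the integral canonical model over $W(\overline{\F}_p)$ of a Shimura variety of Hodge type with hyperspecial level at $p$. When $X$ is proper, it is the N\'eron model of its generic fibre. We show that a N\'eron model, which is a smooth separated algebraic space, still exists when the level at $p$ is replaced by \textit{any} open subgroup, provided $p$ is large in terms of the dimension of the abelian varieties involved. When $X$ is not proper, the same holds relative to $X$. The key point is that every unramified point is the centre of a universal disc, which we construct from the Fontaine--Laffaille module attached to the Lie algebra of the level.
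\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

N\'eron proved that an abelian variety over a discretely valued field has a best smooth model, through which every morphism from a smooth scheme extends. The same is true for proper smooth curves of positive genus, by Liu--Tong \cite{LT16}. For varieties of higher dimension without a group law, the smoothening process \cite[Chapter 3]{BLR90} still gives smooth models containing all the unramified points, but in general none of them has the mapping property.

Shimura varieties are a natural place to look for exceptions. At a prime $p$ of hyperspecial level, those of Hodge type have smooth integral canonical models, see Kisin \cite{Kis10}, and Vasiu \cite{Vas08} used such models to obtain N\'eron models of compact Shimura varieties. For smaller levels the picture is different. The models of Kisin--Pappas \cite{KP18} at parahoric level, and of Pappas--Rapoport \cite{PR26} at levels of type $\Gamma_1(p)$, are in general singular. At level $p^n$, explicit descriptions of N\'eron models are known for certain modular curves. Edixhoven--Parent \cite{EP24} determine minimal regular models in prime level, and Love--Studnia--Vonk \cite{LSV26} construct smooth moduli spaces for non-split Cartan structures of level $p^n$, using Raynaud's full faithfulness theorem to show that they contain all the unramified points when $p \geq 11$. To our knowledge, it has been open whether Shimura varieties of higher dimension have N\'eron models at arbitrary level.

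This paper shows that they do, for Hodge type and large $p$. Put $k = \overline{\F}_p$, $W = W(k)$ and $K = W[1/p]$. Consider a Shimura datum that embeds into the Siegel datum of $\mathrm{GSp}_{2g}$, with a hyperspecial level $G(\Z_p)$ at $p$ and a sufficiently small level away from $p$. Let $X$ be its integral canonical model over $W$. For an open subgroup $H \leq G(\Z_p)$, let $Y_H \to X_K$ be the Shimura variety with level $H$ at $p$. Our first result is:

\begin{thmx}\label{thm:A}
Suppose that $p$ exceeds a constant depending only on $g$. For every open subgroup $H \leq G(\Z_p)$, the cover $Y_H \to X_K$ extends to a morphism $\cY_H \to X$, where $\cY_H$ is a smooth separated algebraic space of finite type over $W$, such that
\begin{equation}\label{eqn:neron}
\Hom_X(Z,\cY_H) \ \stackrel{\sim}{\lra} \ \Hom_{X_K}(Z_K,Y_H)
\end{equation}
for every $X$-scheme $Z$ that is smooth over $W$. If $X$ is proper, then $\cY_H$ is the N\'eron model of $Y_H$: for every smooth $W$-scheme $Z$, every morphism $Z_K \to Y_H$ extends uniquely to $Z \to \cY_H$.
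\end{thmx}

\noindent The bound on $p$ is independent of $H$, and $H$ need not come from an algebraic subgroup. The special fibre of $\cY_H$ is non-empty precisely when $H$ contains a conjugate of the image of inertia at some point of $X(W)$, which happens for subgroups of arbitrarily deep level. We do not treat small primes or ramified base fields, and we do not decide whether $\cY_H$ is a scheme.

The second result determines the tangent spaces of this model. Let $\fg$ be the Lie algebra of $G$ over $\Z_p$, and let $\fh \subset \fg$ be spanned by the logarithms of those elements of $H$ that are unipotent modulo $p$. At a point $y \in \cY_H(W)$ above $x \in X(W)$, these are Galois stable lattices in a crystalline representation, so they correspond to Fontaine--Laffaille modules $M_\fh \subset M_\fg$.

\begin{thmx}\label{thm:B}
The Kodaira--Spencer isomorphism $T_xX \simeq \gr^{-1}M_\fg$ identifies $T_y\cY_H$ with the sublattice $\gr^{-1}M_\fh$.
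\end{thmx}

In the body of this paper, both results are proved for any versal family of $p$-divisible groups; this is Theorem \ref{thm:C}. Versality cannot be omitted.

\begin{example}
Let $X = \Spec W[a,b,(1+pab)^{-1}]$, and consider the cover
\[
Y \ : \ c^p = 1+pab
\]
of $X_K$. It parametrises level structures on the Kummer extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$ with parameter $1+pab$. Suppose that $Y$ had a smooth model $\cY$ satisfying \eqref{eqn:neron}. Taking $c=1$, both coordinate axes lift to $\cY$, through the same point above the origin. Hence $\cY \to X$ is \'etale at that point, and $1+pab$ is a $p$-th power in $W[[a,b]]$. This is false, since a $p$-th power which is $1$ modulo $p$ is $1$ modulo $p^2$.
\end{example}

Section \ref{sec:level} translates level structures into Fontaine--Laffaille modules. As in \cite{LSV26}, a full faithfulness theorem is what extends a level structure from the generic fibre; here it is that of Faltings \cite{Fal89}. Section \ref{sec:discs} constructs the universal discs, by running the explicit deformation theory of Faltings \cite[\S 7]{Fal99} with the lattice $M_\fh$ in place of the Lie algebra of a reductive group. Section \ref{sec:neron} algebraises these discs and glues them.

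\section{Level structures and Fontaine--Laffaille modules}
\label{sec:level}

The purpose of this section is to attach linear algebra data to an arbitrary level structure, and to state the results from $p$-adic Hodge theory that we use.

\textbf{Notation.} We write $\sigma$ for Frobenius. Let $\Lambda = \Z_p^h$, let $G$ be a closed subgroup of $\GL(\Lambda \otimes \Q_p)$, and put $G(\Z_p) := G(\Q_p) \cap \GL(\Lambda)$ and $\fg := \Lie G \cap \End \Lambda$. Henceforth we assume that $p > 2h^2+10$ and that $p$ is large enough for Theorem \ref{thm:FL}. These conditions depend only on $h$.

\subsection{The Lie algebra of an open subgroup}
\label{subsec:lie}

Let $x$ be an endomorphism of a free module of rank $r \leq h^2$ over $\Z_p$ or $W$. If $x$ is nilpotent modulo $p$, we say that $1+x$ is \emph{residually unipotent}. Then $p$ divides $x^r$. Since $p > 2r$, the series $\log(1+x)/x$ and $(e^x-1)/x$ converge to integral endomorphisms, the terms of degree at least $p$ in $\log(1+x)$ are divisible by $p$, and $\log(1+x)$ modulo $p^n$ depends only on $x$ modulo $p^n$. We need the following $p$-adic version of Nori's correspondence, due to Finis--Lapid \cite[\S 3]{FiL18}.

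\begin{theorem}\label{thm:FL}
Let $p$ be large in terms of $h$, and let $H \leq \GL_h(\Z_p)$ be a closed subgroup. The $\Z_p$-span $\fh$ of the logarithms of the residually unipotent elements of $H$ is a Lie algebra. Every residually unipotent $g \in \GL_h(\Z_p)$ with $\log g \in \fh$ belongs to $H$.
\end{theorem}

Fix an open subgroup $H \leq G(\Z_p)$ with Lie algebra $\fh \subset \fg$, and an integer $n \geq 1$ with $p^n\fg \subset \fh$. Set
\[
\fn := \{ x \in \fg : [x,\fh] \subset \fh \}, \qquad \qquad \fq := \fn/\fh.
\]
For a residually unipotent $g$ we have
\begin{equation}\label{eqn:Ad-ad}
(\Ad g - 1)\,\fn \subset \fh \quad \Longleftrightarrow \quad [\log g,\fn] \subset \fh.
\end{equation}
Indeed, either condition makes the operator in question a topologically nilpotent endomorphism of $\fh$, and the other operator is its product with one of the two series above.

Let $H^+$ be the subgroup generated by the residually unipotent elements of $H$. It is open and normal in $H$, of index prime to $p$. Define
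\[
N := \{ g \in G(\Z_p) : \Ad g \text{ preserves } \fh \text{ and acts trivially on } \fq \}, \qquad H' := HN, \qquad \Delta := H'/N.
\]
By \eqref{eqn:Ad-ad} we have $H^+ \subset N$, so $\Delta$ is a subgroup of $\mathrm{Aut}(\fq)$ of order prime to $p$. By Theorem \ref{thm:FL} the group $H^+$ is determined by $\fh$, so it is normal in $H'$.

\subsection{Fontaine--Laffaille modules}
\label{subsec:FL}

Let $S$ be the $p$-adic completion of a smooth $W$-algebra, or a power series ring over $W$. Recall from \cite[\S II]{Fal89} that a \emph{Fontaine--Laffaille module} over $S$, or FL module, is a finitely generated filtered $S$-module $L$ with an integrable connection and, for each lift of Frobenius, divided Frobenius maps $\varphi_i : \Fil^i L \to L$ whose images generate $L$, subject to the usual compatibilities. If $L$ is torsion free then $\varphi_i = p^{-i}\varphi$. All our FL modules have weights in $[-2,2]$. For the following facts we refer to \cite{FoL82}, \cite[Theorems 2.1, 2.3, 2.6, 7.1]{Fal89} and \cite[\S 4]{Fal99}, and to \cite{LMP24} for power series rings.

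\begin{enumerate}
\item[(F1)] FL modules form an abelian category with strict morphisms, and may be pulled back along any $W$-algebra map. Both $L$ and $\gr^i L$ are locally direct sums of modules $S$ and $S/p^a$.

\item[(F2)] There is an exact covariant functor $\bT$ from FL modules to $\Z_p$-local systems on $\Spec S[1/p]$, which preserves elementary divisors and commutes with pull-back. If $S$ is the completion of a smooth algebra, then $\bT$ is fully faithful and its image is stable under subquotients. Over $W$, it commutes with duals of free modules and with tensor products, within our range of weights.

\item[(F3)] The Dieudonn\'e module $\cM$ of a $p$-divisible group over $S$ is an FL module with weights in $[0,1]$. The local system $\bT(\cM)$ is the dual of the Tate module, and $\bT(\End \cM) = \End \bT(\cM)$.

\item[(F4)] Let $C$ be the completion of $\overline{K}$, let $A = A_{\rm cris}(\cO_C)$, and let $t \in A$ be the cyclotomic period. For $u : S \to \cO_C$, write $L(u)$ for the value of the crystal $L$ on $A$. If $L$ has weights in $[-1,1]$, there are $A$-linear maps
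\[
\alpha : L(u) \lra \bT(L)_u \otimes A, \qquad \beta : \bT(L)_u \otimes A \lra L(u), \qquad \alpha\beta = t^2, \quad \beta\alpha = t^2,
\]
natural in $L$ and compatible with pull-back. For $S = W$, the map $\alpha$ is Galois equivariant up to a fixed Tate twist.
\end{enumerate}

Over Witt vectors we also use the splitting of Wintenberger \cite[\S 3]{Win84}, and the description of $\bT$ due to Wach \cite{Wac97}, see also \cite[\S V.2]{Ber04} and \cite{Tsu20}. Given a grading $L = \bigoplus L^i$ of a free FL module that splits its filtration, let $\mu(z)$ act on $L^i$ by $z^i$. Then $\varphi = \Phi \circ \mu(p)$ for a $\sigma$-linear bijection $\Phi$ of $L$.

\begin{enumerate}
\item[(F5)] FL modules over $W$, of arbitrary weights, have a functorial grading that splits the filtration and is compatible with tensor products and duals.

\item[(F6)] Let $k' \supset k$ be algebraically closed, let $K' = W(k')[1/p]$, and let $\Omega$ be the tilt of its completed algebraic closure. There is a unit $\xi \in W(C^\flat) \subset W(\Omega)$ such that, for every free FL module $L$ over $W(k')$ with weights in $[-1,1]$ and every grading splitting its filtration,
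\[
\bT(L) \ \simeq \ \{ v \in L \otimes W(\Omega) : (\Phi \otimes \sigma)(\mu(\xi)v) = v \}
\]
as representations of $\Gal(\overline{K'}/K'(\mu_{p^\infty}))$. This is compatible with graded morphisms, and with the formation of $\End L$ when $L$ has weights in $[0,1]$.
\end{enumerate}

\subsection{Versal families}
\label{subsec:versal}

Let $X$ be a smooth separated $W$-scheme of finite type and relative dimension $d$. Let $\cB$ be a $p$-divisible group of height $h$ over $X$, and let $\cT \to X_K$ be a reduction to $G(\Z_p)$ of the torsor of trivialisations of its dual Tate module $T$.

Let $x \in X(W)$, and let $M$ be the Dieudonn\'e module of $\cB_x$. The twist of $\fg$ by $\cT$ is a saturated local subsystem of $\End T$, so it defines a saturated FL submodule $M_\fg \subset \End M$. We give $M = M^0 \oplus M^1$ the grading of (F5), and write $\nu \in \End M$ for the projection onto $M^1$. Thus
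\begin{equation}\label{eqn:nu}
[\delta,\nu] = \delta \qquad \text{for all } \delta \in (\End M)^{-1}.
\end{equation}
We have $\nu \in M_\fg$. Indeed, $G$ is the stabiliser of a line in a tensor construction. The functor $D_{\rm cris}$ turns this into a graded line, whose stabiliser $G_M$ therefore contains the image of $\mu$, and $\Lie G_M = M_\fg[1/p]$.

\begin{definition}
We say that $(X,\cB,\cT)$ is \emph{versal} if, for every $x \in X(W)$, the Kodaira--Spencer map $T_xX \to \gr^{-1}\End M$ is an isomorphism onto $\gr^{-1}M_\fg$.
\end{definition}

Until \S \ref{subsec:shimura} we fix a versal family. Put $Y := \cT/H$ and $Y' := \cT/H'$, and let $\oY \to \oY'$ be the normalisations of $X$ in these covers. They are finite over $X$. If $Z$ is a normal $X$-scheme, flat over $W$, then $X$-morphisms $Z \to \oY$ are the same as $X_K$-morphisms $Z_K \to Y$.

On $Y'$, the modules $\fh$, $\fn$ and $\fq$ define local systems, which we denote by the same letters. A geometric point $y$ of $Y'$ gives a lattice $\fh_y \subset \End T_y$ and a $\Delta$-orbit of isomorphisms $\fq \simeq \fq_y$. By the definition of $N$, these two data determine $y$ among the points with the same image in $X_K$.

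If $y \in \oY'(W)$ lies above $x$, we obtain graded, $\Phi$-stable lattices
\[
p^nM_\fg \ \subset \ M_\fh \ \subset \ M_\fn \ \subset \ M_\fg, \qquad \qquad Q := M_\fn/M_\fh.
\]
Since $\fn$ is the kernel of $\fg \to \fh^\vee \otimes \fg/\fh$, it follows from (F2) that $M_\fn$ is the normaliser of $M_\fh$ in $M_\fg$. In particular $M_\fh$ is a Lie algebra, and $\nu \in M_\fn$. By \eqref{eqn:nu} applied to $p^n\nu \in M_\fh$, we also have
\begin{equation}\label{eqn:normaliser}
M_\fn^{-1} = \{ \delta \in (\End M)^{-1} : [\delta,M_\fh] \subset M_\fh \}.
\end{equation}

\section{Universal discs}
\label{sec:discs}

This section shows that every point of $\oY(W)$ is the centre of a formal disc of dimension $d$, through which every smooth scheme passing through the point factors. We first do this for $\oY'$, whose points are described by linear algebra, and then compute enough of the monodromy of the disc to lift it to $\oY$. Throughout, we fix $y \in \oY'(W)$ above $x \in X(W)$ and keep the notation of \S \ref{subsec:versal}.

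\subsection{Periods of deformations}

Let $S = W[[z_1,\ldots,z_m]]$, with the ideal $I = (z_1,\ldots,z_m)$ and the Frobenius lift $\sigma(z_i) = z_i^p$. A map between two such rings is \emph{pointed} if it respects these ideals.

\begin{definition}
A \emph{deformation of $y$} over $S$ consists of a free FL module $\cM$ and FL submodules $\cH \subset \cN \subset \End \cM$, identified modulo $I$ with $M$ and $M_\fh \subset M_\fn$, together with an isomorphism of FL modules
\[
\iota : \cN/\cH \ \stackrel{\sim}{\lra} \ Q \otimes_W S
\]
which is the identity modulo $I$. Replacing both $M_\fh$ and $M_\fn$ by $M_\fg$ gives the notion of a \emph{deformation of $x$}.
\end{definition}

Horizontal sections identify $\cM \otimes_S K[[z]]$ with $M \otimes_W K[[z]]$, compatibly with $\varphi$. In this frame the filtration of $\cM$ is $(1+\tau)\Fil^\bullet M$ for a unique element
\[
\tau \ \in \ (\End M)^{-1} \otimes_W I\,K[[z]],
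\]
which we call the \emph{period}. Up to sign, its linear part is the Kodaira--Spencer map at the origin.

\begin{lemma}\label{lem:periods}
Let $\tau,\tau'$ be the periods of two deformations of $y$ over $S$. If $\tau \equiv \tau'$ modulo $I^j$, with $j \geq 1$, then the part of degree $j$ of $\tau'-\tau$ has coefficients in $M_\fh^{-1}$. If $\tau = \tau'$, the deformations are isomorphic. The same holds for deformations of $x$, with $M_\fg^{-1}$ in place of $M_\fh^{-1}$.
\end{lemma}

\begin{proof}
Let $L$ be one of $\cM,\cH,\cN$, and view $L/I^iL$ as a lattice in the horizontal frame modulo $I^i$. Since its graded pieces are torsion free, its filtration is determined by the lattice and by $\tau$ modulo $I^i$. The module $L$ is generated by the images of the divided Frobenius maps, and $\sigma(I^i) \subset I^{i+1}$. Hence the filtered lattice $L/I^iL$ determines the lattice $L/I^{i+1}L$. For the same reason, $\iota$ modulo $I^i$ determines $\iota$ modulo $I^{i+1}$. By induction, the two deformations have the same three lattices and the same map $\iota$ modulo $I^{j+1}$. If $\tau = \tau'$, we conclude by passing to the limit.

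Now work modulo $I^{j+1}$, and put $J = I^j/I^{j+1}$. The two filtrations differ by $1+\delta$, where $\delta = \tau'-\tau$. Two split filtrations on $L$ that agree modulo $J$ differ by maps
\[
\Fil^i L_0 \ \lra \ (L_0/\Fil^i L_0) \otimes J, \qquad \qquad L_0 := L/IL,
\]
and here these maps are induced by $\delta$. For $L = \cM$ this shows that $\delta$ has coefficients in $\End M$. For $L = \cH$ it shows that these coefficients normalise $M_\fh$, so they lie in $M_\fn^{-1}$ by \eqref{eqn:normaliser}.

Finally, lift $\nu$ to $\tilde\nu \in \Fil^0\cN$ for the first filtration. By \eqref{eqn:nu}, the element $\tilde\nu + \delta$ lies in $\Fil^0\cN$ for the second. The map $\iota$ sends both elements into $\Fil^0Q \otimes S$. The image of $\delta$ in $Q \otimes J$ therefore lies in $\Fil^0$. As it has degree $-1$, it vanishes. The proof for deformations of $x$ is the special case $Q = 0$.
\end{proof}

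\begin{corollary}\label{cor:versal}
Let $R = W[[s_1,\ldots,s_d]]$ carry a deformation of $y$ whose Kodaira--Spencer map is an isomorphism $W^d \simeq M_\fh^{-1}$. Then every deformation of $y$ is its pull-back along a unique pointed map $R \to S$. The same holds for $x$ and $M_\fg^{-1}$.
\end{corollary}

\begin{proof}
Suppose a pointed map matches the periods modulo $I^j$. By Lemma \ref{lem:periods}, we can alter it in degree $j$ so that it matches them modulo $I^{j+1}$. In the limit the periods agree. The map is unique because its linear correction at each step is.
\end{proof}

\subsection{The disc through $y$}

Choose a basis $E_1,\ldots,E_d$ of $M_\fh^{-1}$, and note that $E_iE_j = 0$. Let $R = W[[s_1,\ldots,s_d]]$ and $D := \Spec R$. Give $\cM := M \otimes_W R$ the constant filtration and the Frobenius
\[
u \circ (\varphi \otimes \sigma), \qquad \qquad u := 1 + s_1E_1 + \cdots + s_dE_d.
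\]
We write $\varphi$ also for the operator $\varphi \otimes \sigma$ on $\End M \otimes K[[s]]$, and consider the product
\begin{equation}\label{eqn:dwork}
\Theta := u \cdot \varphi(u) \cdot \varphi^2(u) \cdots, \qquad \qquad \varphi^j(u) = \exp\Big( \sum_i s_i^{p^j}\varphi^j(E_i) \Big).
\end{equation}
It intertwines $\varphi \otimes \sigma$ with the Frobenius of $\cM$. We give $\cM$ the connection whose horizontal sections are $\Theta M$.

\begin{prop}\label{prop:disc}
There is a morphism $D \to \oY'$ sending the origin to $y$, along which the Dieudonn\'e module of $\cB$ pulls back to $\cM$, and whose Kodaira--Spencer map at the origin is an isomorphism onto $\gr^{-1}M_\fh$. If $Z \to \oY'$ is a morphism from a smooth $W$-scheme and $z \in Z(W)$ maps to $y$, then the completion of $Z$ along $z$ factors through a unique pointed morphism to $D$.
\end{prop}

\begin{proof}
The form $\omega = d\Theta \cdot \Theta^{-1}$ satisfies
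\[
\omega = du \cdot u^{-1} + \Ad(u)\,\varphi(\omega).
\]
Since $p\varphi(M_\fh) \subset M_\fh$ and $\sigma$ is divisible by $p$ on $1$-forms, the right hand side is an $s$-adic contraction of $M_\fh \otimes \Omega^1_R$. Hence $\omega \in M_\fh \otimes \Omega^1_R$. Both $\ad\omega$ and $\Ad u - 1$ preserve $M_\fg \otimes R$ and send $M_\fn \otimes R$ into $M_\fh \otimes R$. Therefore $\cM$ is an FL module, the modules
\[
\cH := M_\fh \otimes R, \qquad \cN := M_\fn \otimes R, \qquad \cG := M_\fg \otimes R
\]
are FL submodules of $\End \cM$, and $\cN/\cH$ is the constant FL module $Q \otimes R$. We have thus defined deformations of $y$ and of $x$, whose period has linear part $-\sum s_iE_i$.

By versality, Corollary \ref{cor:versal} applies to the completion of $X$ along $x$, and gives a map $D \to X$ inducing $\cM$. Applying $\bT$, we see that the monodromy of $\cT$ on $D_K$ preserves $\fh$, and acts on $\fq$ through $\Gal(\overline{K}/K)$ as it does at $y$. It is therefore contained in $H'$, and the map lifts to $D \to \oY'$ through $y$.

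Now consider $(Z,z)$. By (F2), the local systems $\fh \subset \fn$ on $Z_K$ come from FL submodules. The monodromy of $\fq$ has order prime to $p$. By Abhyankar's lemma, $\fq$ is thus pulled back from $\Spec K$ after replacing $Z$ by an \'etale neighbourhood of $z$, and full faithfulness provides $\iota$. So the completion of $Z$ carries a deformation of $y$, and Corollary \ref{cor:versal} gives a unique pointed morphism to $D$ inducing it. This is a morphism over $X$, by the uniqueness statement for deformations of $x$. It is a morphism over $\oY'$, because two lifts to a finite \'etale cover of a connected scheme agree once they agree at a point.
\end{proof}

The $W$-points of $D$ are the tuples $a \in (pW)^d$. The crystalline identification of $M$ with the fibre of $\cM$ at $a$ is $\Theta(a)$, so the Hodge filtration of $a$ is $\Theta(a)^{-1}\Fil^\bullet M$.

\begin{lemma}\label{lem:W-points}
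For every $\delta \in pM_\fh^{-1}$, some point of $D(W)$ has Hodge filtration $(1+\delta)\Fil^\bullet M$.
\end{lemma}

\begin{proof}
By the Campbell--Hausdorff formula, the sets $\Gamma_m = \exp(p^mM_\fh)$ for $m \geq 1$ are groups, and $\Gamma_m/\Gamma_{m+1} \simeq M_\fh/p$ is central in $\Gamma_1/\Gamma_{m+1}$. We have $\varphi^j(E_i) \in p^{-j}M_\fh$. So \eqref{eqn:dwork} shows that $\Theta(a) \in \Gamma_1$, and that
\[
\Theta(a+b) \ \equiv \ \exp\Big(\sum b_iE_i\Big)\,\Theta(a) \pmod{\Gamma_{m+1}} \qquad \text{for } b \in (p^mW)^d.
\]
Suppose that $\Theta(a)(1+\delta) = \kappa\pi$, where $\kappa \in \Gamma_m$ and $\pi$ preserves $\Fil^\bullet M$; for $m=1$ this holds with $a=0$. Choose $b$ to cancel the part of degree $-1$ of $\log\kappa$, and absorb the remaining part into $\pi$. This gives the same relation for $a+b$ and $m+1$. In the limit, $\Theta(a)(1+\delta)$ preserves $\Fil^\bullet M$.
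\end{proof}

\subsection{The monodromy of the disc}

By Lang's theorem $M = \Lambda_0 \otimes W$, where $\Lambda_0 := M^{\Phi = 1}$. We view $\GL(M/p^n)$ as the $k$-points of the Greenberg transform of $\GL(\Lambda_0/p^n)$, an algebraic group over $\F_p$. Let $\widetilde{N} \subset \GL(M)$ be the group generated by the conjugates of $\mu(W^\times)$ and $1+M_\fh^{-1}$ under all powers of $\Phi$. Let $\widetilde{U}$ be the normal subgroup generated by the conjugates of $1+M_\fh^{-1}$. Their images modulo $p^n$ are generated by connected subgroups and are stable under Frobenius, so they are the $k$-points of connected algebraic groups $\bU \trianglelefteq \bN$ over $\F_p$.

\begin{lemma}\label{lem:unipotent}
The logarithm of any unipotent element of $\bU(k)$ lies in the image of $M_\fh$ in $\End(M/p^n)$.
\end{lemma}

\begin{proof}
The group $\widetilde{N}$ preserves $M_\fh$ and $M_\fn$. The group $\widetilde{U}$ is generated by exponentials of elements of $M_\fh$ of square zero, so it lies in $G_M$ and acts trivially on $Q$. Let $\fz$ be the centre of the Lie ring $Q$. It commutes with $\nu$, so it has degree $0$. Since it is $\Phi$-stable, $\widetilde{N}$ acts trivially on it.

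Let $g \in \widetilde{U}$ be residually unipotent. Then $\log g \in M_\fg$, and $[\log g,M_\fn] \subset M_\fh$ as in \eqref{eqn:Ad-ad}. Hence $\log g$ has a class $\lambda(g) \in \fz$, which depends only on $g$ modulo $p^n$. This defines an $\bN(k)$-invariant function $\lambda$ on the unipotent elements of $\bU(k)$. We must show that it vanishes.

First, $\lambda$ is additive on every unipotent subgroup. The preimage in $\widetilde{U}$ of such a subgroup acts unipotently on $M/p$ and $M_\fn/p$. If $x_1,x_2,\ldots$ are logarithms of its elements, any product of $h^2$ of the operators $\ad x_i$ is therefore divisible by $p$ on $M_\fn$. It follows that for $j \geq 2$
\[
[x_1,[x_2,\ldots,[x_{j-1},x_j]\ldots]] \ \in \ p^{\lfloor (j-2)/h^2 \rfloor}M_\fh.
\]
The term of degree $j$ of the Campbell--Hausdorff series is a combination of such brackets with denominator dividing $p^{\lfloor (j-1)/(p-1) \rfloor}$, see \cite[IV.3.2]{Laz65}. So it lies in $M_\fh$, as required.

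Let $\bR$ be the unipotent radical of $\bU$. The quotient $\bU/\bR$ is reductive and generated by unipotent elements, hence semisimple. By Steinberg \cite{Ste62}, its group of $k$-points is perfect, with finite Schur multiplier of order prime to $p$. As $p^n\fz = 0$, the restriction of $\lambda$ to $\bR(k)$ extends uniquely to a homomorphism $\lambda' : \bU(k) \to \fz$, which is $\bN(k)$-invariant by uniqueness. For $E \in M_\fh^{-1}$, the element $1+E$ is conjugate under $\mu(W^\times)$ to its own square, so it is killed by $\lambda'$. The same applies to the other generators of $\bU(k)$. Thus $\lambda' = 0$, and $\lambda$ vanishes on $\bR(k)$.

Every unipotent element lies in the unipotent radical $\mathbf{V}$ of a Borel subgroup of $\bU$. The group $\mathbf{V}/\bR$ is generated by commutators with a maximal torus. Since $\lambda$ is an invariant homomorphism on it, $\lambda$ vanishes.
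\end{proof}

\begin{prop}\label{prop:lift}
The morphism $D \to \oY'$ lifts to $\oY$, through any given point of $\oY(W)$ above $y$. The lift has the universal property of Proposition \ref{prop:disc} for $\oY$.
\end{prop}

\begin{proof}
Let $V \to D_K$ be the pull-back of $Y \to Y'$. It suffices to show that $V$ splits completely after a finite extension of $K$. Indeed, a component of $V$ with a $K$-point then has degree one, and the universal property follows by connectedness as before.

Let $k'$ be an algebraic closure of the fraction field of $k[[s]]$. Map $R \to W(k')$ by $s_i \mapsto [s_i]$, which is compatible with Frobenius, and apply (F6) to $\cM \otimes_R W(k')$ with the constant grading. In a basis of $\Lambda_0$, the fibre of $T/p^n$ is the set of solutions in $W_n(\Omega)^h$ of
\[
a\,\sigma(v) = v, \qquad \qquad a := u([s]) \cdot \sigma(\mu(\xi)) \ \in \ \bN(\Omega).
\]
By Lang's theorem there is $P \in \bN(\Omega)$ with $a\,\sigma(P) = P$. Then $P$ identifies $\Lambda_0/p^n$ with $T/p^n$. Since $P$ normalises the image of $M_\fh \otimes W_n(\Omega)$, it identifies the image of $M_\fh^{\Phi=1}$ with that of $\fh$.

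Let $\gamma \in \Gal(\overline{K'}/K'\overline{K})$. It acts on $T/p^n$ by the matrix $P^{-1}\gamma(P) \in \bN(\F_p)$. The image of $a$ in $\bN/\bU$ is defined over the algebraically closed field $C^\flat$, hence so is the image of $P$. As $\gamma$ fixes $C^\flat$, we get
\[
P^{-1}\gamma(P) \ \in \ \bU(\F_p).
\]
The group $\Gal(\overline{K'}/K'\overline{K})$ is pro-$p$, so this element is unipotent. By Lemma \ref{lem:unipotent}, the logarithm of the monodromy of $\gamma$ lies in $\fg \cap (\fh + p^n\End\Lambda) = \fh$. By Theorem \ref{thm:FL} that monodromy lies in $H^+$, which is normal in $H'$ and so acts trivially on $H'/H$. Thus $V$ splits over $K'F$, for some finite extension $F/K$.

Put $R_m = \cO_F[[s_1^{1/p^m},\ldots,s_d^{1/p^m}]]$. The field $K'F$ is the completed maximal unramified extension of the union of the fraction fields of the $R_m$, for the Gauss valuation. For large $m$, the pull-back of $V$ to $R_m[1/p]$ is therefore unramified along the special fibre. By purity of the branch locus it extends to an \'etale cover of the strictly henselian ring $R_m$, so it splits. Hence $\Spec R_m[1/p]$ surjects onto each component of $V_F$. It has only one geometric point above the origin of $D_F$, so each component has degree one.
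\end{proof}

\section{The N\'eron model over $W$}
\label{sec:neron}

The main purpose of this section is to prove Theorem \ref{thm:C}. We replace the discs of Section \ref{sec:discs} by smooth schemes of finite type, and glue these along an \'etale equivalence relation. To see that the result is separated, we must also control the points of the discs over ramified extensions.

\subsection{Charts}

Let $U \to \oY'$ be a morphism from a smooth $W$-scheme. By Proposition \ref{prop:disc}, at every $u \in U(W)$ the Kodaira--Spencer map takes the form
\begin{equation}\label{eqn:KS}
T_uU \ \lra \ \gr^{-1}M_\fh.
\end{equation}

\begin{definition}
A \emph{chart} is a morphism $U \to \oY$ from a smooth affine $W$-scheme, \'etale on generic fibres, such that \eqref{eqn:KS} is an isomorphism for every $u \in U(W)$.
\end{definition}

The completion of a chart along any $W$-point is isomorphic to the universal disc through its image, since the pointed morphism to that disc is bijective on tangent spaces.

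\begin{prop}\label{prop:charts}
There is a chart $U$ such that every morphism $Z \to \oY$ from a smooth $W$-scheme lifts to $U$, \'etale-locally on $Z$.
\end{prop}

\begin{proof}
Let $y \in \oY(W)$. Apply Artin approximation \cite{Art69} to the disc $D \to \oY$ through $y$, taking as unknowns only the terms in $(s_1,\ldots,s_d)^2$. This gives an \'etale neighbourhood $U_y$ of the origin of $\mathbb{A}^d_W$ and a map $U_y \to \oY$ through $y$, for which \eqref{eqn:KS} is an isomorphism at the origin.

After shrinking $U_y$, the length $c$ of $\gr^{-1}(M_\fg/M_\fh)$ is the same at all its $W$-points, by (F1). The Jacobian determinant $j$ of $U_y \to X$ has valuation at least $c$ at each $W$-point, with equality exactly when \eqref{eqn:KS} is an isomorphism. As the special fibre is reduced, $j/p^c$ is a regular function. Inverting it, we obtain a chart through $y$.

Let $Z \to \oY$ be given. A closed point of $Z_k$ lifts to some $z \in Z(W)$, and the completion of $Z$ along $z$ maps to any chart through the image of $z$. By Artin approximation, so does an \'etale neighbourhood. Apply this to a smooth $W$-scheme of finite type whose $W$-points surject onto $\oY(W)$, which exists by \cite[3.1, Theorem 3]{BLR90}. By quasi-compactness, finitely many $U_y$ cover $\oY(W)$. We take for $U$ their disjoint union with a finite affine cover of $Y$.
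\end{proof}

\subsection{Ramified points}

By Fontaine \cite[\S\S 5.1--5.3]{Fon94}, for $1 \leq r \leq p-1$ the ring $A$ has a Galois equivariant quotient
\[
A_r := A/I^{[r]} = W(\cO_{C^\flat})/([\varepsilon]-1)^r,
\]
in which $t$ is a unit multiple of $[\varepsilon]-1$. These rings are local and $p$-torsion free, and the maps $A \to \cO_C$ and $A \to W$ factor through $A_1$. For all $a \geq 1$ and $3 \leq r \leq p-1$, we have an injection
\begin{equation}\label{eqn:t2}
t^2 \ : \ A_{r-2}/p^a \ \hookrightarrow \ A_r/p^a.
\end{equation}

\begin{prop}\label{prop:ramified}
Let $D_1,D_2$ be the discs through $y_1,y_2 \in \oY'(W)$. If there are points $u_i \in D_i(\cO_C)$ with the same image in $\oY'$, then $y_2$ is the image of a point of $D_1(W)$.
\end{prop}

\begin{proof}
Write $u$ for the common image, and use a subscript $i$ for objects attached to $D_i$. The points $y_1,y_2$ have the same reduction in $X$, so their Dieudonn\'e modules are the same $F$-crystal $M$, with two filtrations $\Fil_1$ and $\Fil_2$. We compare in turn the lattices, their quotients, and the filtrations.

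The module $\cG(u) := \cG_i(u_i)$ and its maps $\alpha,\beta$ are pulled back from $X$, so they do not depend on $i$. If $v \in \cH_1(u_1)$, then $\alpha(v) \in \fh_u \otimes A$, and therefore $t^2v = \beta\alpha(v) \in \cH_2(u_2)$. The quotient $\cG(u)/\cH_2(u_2)$ is a sum of modules $A/p^a$. By \eqref{eqn:t2} and symmetry,
\begin{equation}\label{eqn:same}
\cH_1(u_1) \otimes A_5 = \cH_2(u_2) \otimes A_5, \qquad \qquad \cN_1(u_1) \otimes A_5 = \cN_2(u_2) \otimes A_5
\end{equation}
inside $\cG(u) \otimes A_5$, the second equality being proved in the same way.

Taking quotients gives an isomorphism $f : Q_1 \otimes A_5 \to Q_2 \otimes A_5$ with $\alpha_2f = \alpha_1$, where $\alpha_i : Q_i \otimes A \to \fq_u \otimes A$ is the map of (F4). On $D_{i,K}$ the local system $\fq$ is pulled back from $\Spec K$, so we have $\fq_u = \bT(Q_i)$. This gives two Galois actions $\rho_1,\rho_2$ on $\fq_u$, both with values in $\Delta$. For $\gamma \in \Gal(\overline{K}/K)$, the equivariance of the $\alpha_i$ gives
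\[
\alpha_1 \circ e = g \circ \alpha_1, \qquad \text{where } \ e := f^{-1}\gamma(f), \quad g := \rho_2(\gamma)\rho_1(\gamma)^{-1} \in \Delta.
\]
Let $m = |\Delta|$. Then $\alpha_1e^m = \alpha_1$. Composing with $\beta_1$ and using \eqref{eqn:t2}, we find $e^m = 1$ over $A_3$. But $e$ is the identity modulo the maximal ideal and $m$ is prime to $p$, so $1+e+\cdots+e^{m-1}$ is invertible. Hence $e = 1$ over $A_3$. Then $t^2(g-1) = 0$ over $A_3$, and $g = 1$. Thus $\rho_1 = \rho_2$. By full faithfulness, the identity of $\fq_u$ comes from an isomorphism of FL modules $f_0 : Q_1 \to Q_2$. It satisfies $\alpha_2f_0 = \alpha_1$, so $f = f_0$ over $A_3$.

Specialise along $A_3 \to W$. We find that $y_1$ and $y_2$ define the same lattices $M_\fh \subset M_\fn$ in $\End M$, and that the identity of $M_\fn$ induces $f_0$. Specialising \eqref{eqn:same} along $A_5 \to \cO_C$, where both filtrations are induced by the Hodge filtration of $\cB_u$, and then reducing to $k$, we find that $\Fil_1$ and $\Fil_2$ agree on $M_\fh/p$.

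Use the grading of $y_1$, and write $\Fil_2 = (1+\delta)\Fil_1$ with $\delta \in (\End M)^{-1}$. For each $i$, the module $\Fil_2^iM_\fh$ is the graph of a map from $\Fil_1^iM_\fh$ to the part of $M_\fh$ of degree less than $i$. Its component $M_\fh^i \to M_\fh^{i-1}$ is $\ad\delta$. Hence $\delta \in M_\fn$ by \eqref{eqn:normaliser}. Now
\[
\nu \in \Fil_1^0M_\fn, \qquad \qquad \nu+\delta \in \Fil_2^0M_\fn.
\]
Since $f_0$ respects filtrations, $\delta$ has image zero in $Q_1$. Since $f_0$ commutes with $\varphi_0$, we get $\varphi(\delta) \in M_\fh$. But $\varphi(\delta) = p^{-1}\Phi(\delta)$, so $\delta \in pM_\fh^{-1}$.

By Lemma \ref{lem:W-points}, some $a \in D_1(W)$ has Hodge filtration $\Fil_2$. By versality the completion of $X$ embeds into the deformation space of the $p$-divisible group, so Grothendieck--Messing theory shows that $a$ and $y_2$ have the same image in $X(W)$. They define the same lattice $M_\fh$, hence the same Galois lattice. Their $\Delta$-orbits of trivialisations of $\fq$ are both obtained from that of $y_1$ by applying $\bT(f_0)$: for $a$ because $\iota$ is horizontal, and for $y_2$ by the definition of $f_0$. By \S \ref{subsec:versal}, the image of $a$ is $y_2$.
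\end{proof}

\subsection{Glueing}

Let $U$ be the chart of Proposition \ref{prop:charts}. Let $P$ be the normalisation of the closure of $U_K \times_Y U_K$ in $U \times_W U$. It is finite over $U \times_W U$. Any morphism from a normal flat $W$-scheme to $U \times_{\oY} U$ lifts uniquely to $P$.

\begin{prop}\label{prop:etale}
Both projections $P \to U$ are \'etale.
\end{prop}

\begin{proof}
Define $P'$ in the same way using $Y'$. Then $P$ is a union of connected components of $P'$, so it suffices to treat $P'$.

Suppose that $u_1,u_2 \in U(W)$ have the same image in $\oY'$. The completions of $U$ along them are then the same disc, and this gives a section of $P' \to U$ over the completion along $u_1$. The completed local rings of $P'$ at closed points of its special fibre are domains of dimension $d+1$, so the first projection is \'etale along this section.

Every closed point of $P'_k$ lifts to an $\cO_C$-point. By Proposition \ref{prop:ramified}, it therefore has the same image in $U \times U$ as a point at which the first projection is \'etale. There are only finitely many such points in each fibre, so this projection is quasi-finite. By symmetry so is the second. By purity of the branch locus, it remains to show that they are unramified at each generic point of $P'_k$.

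Let $w$ be the valuation of such a point. By quasi-finiteness, its restrictions $v_1,v_2$ along the projections are the valuations of generic points of $U_k$. Let $v$ be its restriction to the function field of the relevant component of $Y'$. It has uniformiser $p$, and its residue field is finitely generated of transcendence degree $d$ over the perfect field $k$. So $v$ is the valuation of the generic point of $Z_k$, for a smooth $W$-scheme $Z \to \oY'$ birational to that component. A neighbourhood of $v_i$ in $U$ maps to $Z$, and at its $W$-points the isomorphism \eqref{eqn:KS} factors as
\[
T_uU \ \lra \ T_zZ \ \lra \ \gr^{-1}M_\fh.
\]
The first map is thus an isomorphism, so $v_i$ is unramified over $v$. The field of $w$ is the compositum of those of $v_1$ and $v_2$. Hence $w$ is unramified over $v$, and over each $v_i$.
\end{proof}

\begin{lemma}\label{lem:order-p}
If $p > 2d+4$, then $R = W[[s_1,\ldots,s_d]]$ has no $W$-automorphism of order $p$.
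\end{lemma}

\begin{proof}
Let $g$ be one. After a linear change of variables, $gs_i - s_i$ lies in the ideal generated by $p$, the $s_j$ with $j > i$, and the monomials of degree two. Put $\epsilon = 1/(2d+3)$, and consider the monomial valuation with
\[
w(p) = 1, \qquad \qquad w(s_i) = (d+1+i)\,\epsilon.
\]
Then $w(gs_i-s_i) \geq w(s_i)+\epsilon$, and hence $w(gf-f) \geq w(f)+\epsilon$ for all $f \in R$. Choose $f$ with $f' := gf-f \neq 0$. Since $(p-1)\epsilon > 1$, the first term of
\[
(g^p-1)f = pf' + \binom{p}{2}(g-1)f' + \cdots + (g-1)^{p-1}f'
\]
has strictly smaller valuation than the others. This contradicts $g^p = 1$.
\end{proof}

We can now prove the general form of Theorems \ref{thm:A} and \ref{thm:B}.

\begin{thmx}\label{thm:C}
Let $(X,\cB,\cT)$ be a versal family of height $h$, and suppose that $p$ exceeds a constant depending only on $h$. For every open subgroup $H \leq G(\Z_p)$, the cover $Y = \cT/H$ of $X_K$ extends to a morphism $\cY \to X$, where $\cY$ is a smooth separated algebraic space of finite type over $W$, with the property \eqref{eqn:neron}. For every $y \in \cY(W)$, the Kodaira--Spencer map is an isomorphism $T_y\cY \simeq \gr^{-1}M_\fh$.
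\end{thmx}

\begin{proof}
By Proposition \ref{prop:etale}, the schemes $P$ and $P \times_U P$ are smooth over $W$. The lifting property of $P$ therefore makes $P \rightrightarrows U$ an \'etale groupoid, with $P \to U \times_W U$ finite and unramified.

We claim that its stabilisers are trivial. This is clear on the generic fibre. At a closed point of $U_k$, the stabiliser is the finite group of automorphisms over $\oY$ of the completed local ring, which is isomorphic to $R$. As $d \leq h^2/4$, it has no element of order $p$ by Lemma \ref{lem:order-p}. An element of order prime to $p$ admits coordinates which are eigenvectors, so it fixes a $W$-point. It is then the identity, by the uniqueness in Proposition \ref{prop:disc}. This proves the claim.

Thus $P \to U \times_W U$ is a closed immersion, and
\[
\cY := U/P
\]
is a smooth separated algebraic space of finite type over $W$. It maps to $\oY$ and has generic fibre $Y$.

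Let $Z$ be an $X$-scheme which is smooth over $W$. A map $Z_K \to Y$ over $X_K$ extends to $Z \to \oY$, and lifts \'etale-locally to $U$ by Proposition \ref{prop:charts}. Any two local lifts define a map to $P$, so they glue to $Z \to \cY$. This extension is unique because $\cY$ is separated. The statement on tangent spaces holds for $U$, hence for $\cY$.
\end{proof}

\subsection{Shimura varieties}
\label{subsec:shimura}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $X$ be the integral canonical model. By \cite[2.3.1--2.3.3]{Kis10}, we may choose a lattice $\Lambda$ of rank $2g$ with stabiliser $G(\Z_p)$, such that $X$ carries an abelian scheme of dimension $g$ whose dual Tate module is the twist of $\Lambda$ by the tower $\cT = \varprojlim Y_H$. Let $\cB$ be its $p$-divisible group.

Let $x \in X(W)$. By \cite[\S 1.5, 2.3.5, 2.3.9]{Kis10}, the de Rham realisations of the tensors defining $G$ cut out a reductive subgroup scheme of $\GL(M)$, and the Kodaira--Spencer map identifies $T_xX$ with $\gr^{-1}$ of its Lie algebra. These tensors correspond to the \'etale ones under the comparison isomorphism, by Blasius \cite{Bla94}. That Lie algebra is therefore $M_\fg$, and $(X,\cB,\cT)$ is versal. Theorem \ref{thm:C} with $h = 2g$ gives \eqref{eqn:neron} and Theorem \ref{thm:B}.

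Finally, suppose that $X$ is proper. By \eqref{eqn:neron}, it suffices to extend a morphism $Z_K \to X_K$ over a smooth $W$-scheme $Z$. By properness it extends outside a closed subset of codimension at least two. By purity of the branch locus, the pull-back of the tower of levels away from $p$ extends to a pro-\'etale cover of $Z$. On this cover the morphism extends, by the extension property \cite[2.3.7, 2.3.8]{Kis10}, and the extension descends to $Z$ because $X$ is separated.
\end{proof}

\end{document}
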